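\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbf B}\newcommand{\Hc}{\mathcal H}\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}\newcommand{\Ic}{\mathcal I}\newcommand{\Dc}{\mathcal D}
\newcommand{\Qc}{\mathcal Q}\newcommand{\Nb}{\mathbf N}\newcommand{\Vb}{\mathbf V}
\newcommand{\Eb}{\mathbf E}\newcommand{\rb}{\mathbf r}\newcommand{\A}{\mathsf A}
\newcommand{\es}{\mathsf e}\newcommand{\Ss}{\mathsf S}\newcommand{\Cs}{\mathsf C}
\newcommand{\pf}{\mathfrak p}\newcommand{\qf}{\mathfrak q}\newcommand{\eps}{\varepsilon}
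\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Var}{Var}

\title[The singular set in codimension two]{A Hausdorff measure bound for the whole interior singular set of area minimizing currents of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the interior singular set of an area minimizing $m$-dimensional integral current in $\R^{m+2}$ has locally finite $\Hc^{m-2}$ measure, with no restriction on the density or on the tangent cones. We also prove that the second fundamental form is locally square integrable across the singular set. The main tool is a random smoothing of cycles of codimension two, which preserves integer multiplicities and decreases the expected mass at a rate that controls the curvature.
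\end{abstract}

\maketitle

\noindent{\footnotesize\textbf{\textit{Key words---}} minimal surfaces, area minimizing currents, regularity theory, singular set, Gaussian random fields}

\section{Introduction and Main Results}

Integral currents solve the oriented Plateau problem in all dimensions and codimensions, but the solutions may be singular. This article is about the size of their singular set, in the following setting.

\begin{assumption}\label{asm:main}
$T$ is an area minimizing $m$-dimensional integral current in $\R^{m+2}$, and $m\ge2$.
\end{assumption}

A point of $\spt T\setminus\spt\partial T$ belongs to $\Reg T$ if $\spt T$ is a smooth submanifold near it. The other points of $\spt T\setminus\spt\partial T$ form the interior singular set $\Sing T$.

In codimension one, the singular set has locally finite $\Hc^{m-7}$ measure by the work of Naber \& Valtorta \cite{NV}. In higher codimension, Almgren \cite{Alm} (see also De Lellis \& Spadaro \cite{DLS}) proved that
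\begin{equation}\label{eq:Almgren}
\dim_{\Hc}(\Sing T)\le m-2 .
\end{equation}
When $m=2$ the singular points are isolated \cite{Chang,DLSS}. For $m\ge3$, Skorobogatova \cite{Sk} bounded by $m-2$ the upper Minkowski dimension of the singular points of density at least $Q$, away from those of density at least $Q+1$. The $(m-2)$-rectifiability of $\Sing T$ is due to De Lellis, Minter \& Skorobogatova \cite{DMS} and, independently, to Krummel \& Wickramasekera \cite{KW}. The latter authors show moreover that $\Sing T$ is locally a finite union of locally compact sets, each of finite $\Hc^{m-2}$ measure near its own points. Caldini \& Skorobogatova \cite{CS} proved that the flat singular points of locally highest density have locally finite measure.

None of these results prevents singularities of lower density from accumulating, with infinite measure, at a point of higher density. Whether the \emph{whole} singular set has locally finite $\Hc^{m-2}$ measure is recorded as an open problem in \cite[Section 1]{CS}. Even for Dir-minimizing $Q$-valued maps, the bound of \cite{DMSV} covers only the points of top multiplicity. We answer the question in codimension two.

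\begin{theorem}\label{thm:main}
For $T$ as in Assumption \ref{asm:main} and every $\Omega\Subset\R^{m+2}\setminus\spt\partial T$,
\[
\Hc^{m-2}(\Sing T\cap\overline\Omega)<\infty .
\]
\end{theorem}

The proof also controls the second fundamental form $A$ of $\Reg T$.

\begin{theorem}\label{thm:curv}
For $T$ and $\Omega$ as in Theorem \ref{thm:main}, $\int_{\Reg T\cap\Omega}|A|^2\,d\|T\|<\infty$.
\end{theorem}

Neither quantity can be bounded by the mass alone. Indeed, the holomorphic curves $\{w^2=\eps g(z)^3\}$, with $g$ a polynomial and $\eps$ small, have bounded mass and arbitrarily many branch points. In contrast, minimizers mod $2$ do satisfy an a priori $L^2$ curvature bound \cite{Lihn}. Our method is specific to codimension two and to a Euclidean ambient space, and it does not bound the Minkowski dimension of the whole singular set.

We use no center manifold and no frequency function, and \eqref{eq:Almgren} is the only input from Almgren's theory. Several ingredients have classical origins. Realizing a current of codimension two as the Jacobian of a circle-valued map, and comparing it with level sets, goes back to Almgren, Browder \& Lieb \cite{ABL}. The expected volume of a Gaussian zero set is given by the Kac--Rice formula \cite{AW,EK}. Averaging second variations over translations rotated in the normal bundle is an idea of Micallef \cite{Mic}, and Lemma \ref{lem:complex} is a quantitative form of Morgan's theorem on pairs of planes \cite{Mor}. For holomorphic hypersurfaces, the sign in Lemma \ref{lem:heat} is related to the positivity of $(dd^c\psi)^2$ for plurisubharmonic $\psi$; compare \cite{Ber}.

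\section{Notation}

\begin{align*}
&\B_r(x),\ \B_r&&\text{open balls in $\R^{m+2}$, the second centered at $0$;}\\
&\mu,\ d(x)&&\text{the measure $\|T\|$ and the distance from $x$ to $\spt T$;}\\
&\Theta(x,r)&&\text{the ratio $\mu(\B_r(x))/(\omega_mr^m)$;}\\
&v\cdot v'&&\text{the complex \emph{bilinear} product on $\C^{m+2}$;}\\
&\nu&&\text{$n_1+in_2$, for an oriented orthonormal basis $n_1,n_2$ of the normal plane;}\\
&J&&\text{the antisymmetric matrix with $Jn_1=n_2$ that kills the tangent plane;}\\
&\nabla^T&&\text{the gradient along $T$;}\\
&\gamma&&\text{the standard Gaussian measure on $\R^{m+2}$;}\\
&V_\alpha&&\text{the divergence-free vector field $\pm{*d\alpha}$ dual to $d\alpha$, for an $m$-form $\alpha$.}
\end{align*}
The sign of $V_\alpha$ is chosen so that the oriented zero set of a smooth function $F$ with values in $\C$, having $0$ as a regular value, is the current $\alpha\mapsto\frac1{2\pi}\int\im(\nabla F/F)\cdot V_\alpha$. Note that $J\nu=-i\nu$ and $|J(y)-J(y')|=\sqrt2\,|\vec T(y)-\vec T(y')|$. Constants $c,C$ depend only on $m$ and on the number $\Lambda$ below, while $C_T$ may depend on $T$. We refer to \cite{Sim} for the monotonicity formula, Allard's theorem, the Michael--Simon inequality and the basic theory of currents.

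\section{Key preliminary results}

By \eqref{eq:Almgren}, giving multiplicity one to each component of $\Reg T$ creates no interior boundary. The resulting current $T'$ is minimizing because $\|T\|=\|T'\|+\|T-T'\|$. It has the same singular set as $T$, and the density of $T$ is locally bounded. After rescaling we may therefore assume the following.

\begin{assumption}\label{asm:norm}
$T$ is area minimizing and has no boundary in $\B_{64}$, it has multiplicity one, and $\mu(\B_r(x))\le\Lambda r^m$ whenever $\B_r(x)\subset\B_{64}$.
\end{assumption}

This class is invariant under blow-ups of balls $\B_{64r}(x)\subset\B_{64}$. When proving estimates on $\B_1$ we may suppose that $\spt T$ meets $\B_1$.

Fix $\eps_0>0$ below Allard's threshold. For $y\in\spt T$, let $\rb(y)$ be the supremum of the radii $r\le1$ with $\Theta(y,r)\le1+\eps_0$, and let $\rb(y)=0$ if there is none. In $\B_{c\rb(y)}(y)$ the current is a graph with scale-invariant $C^3$ bounds, and $\rb\ge c\rb(y)$ there. Also
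\begin{equation}\label{eq:Allard}
\Theta(y,r)-1\le Cr/\rb(y)\qquad(r\le1).
\end{equation}
For $y\in\Reg T$ and integers $j\ge0$ put
\[
a_j(y)^2=2^{j(m+2)}\int_{\B_{2^{-j}}(y)}|J(y')-J(y)|^2\,d\mu(y'),\qquad D_j(y)=\Theta(y,2^{-j})-\Theta(y,2^{-j-1}).
\]
Then $\sum_jD_j\le C$, and $a_j^2\to c|A|^2$ on $\Reg T$. We group the scales into doubly dyadic blocks by setting
\[
\Nb_n(r)=1+\max_{j\le2^n}\int_{\B_r}a_j^2\,d\mu,\qquad \Vb_n(r)=2^{-n}+2^n\mu\big(\B_r\cap\{\rb<2^{-2^n}\}\big),
\]
and $\Eb_n(r)=\Nb_n(r)+\sum_{l\le n}\Vb_l(r)$. The radius is omitted when $r=16$. Most of the article is devoted to the following estimates.

\begin{proposition}\label{prop:key}
There is $\gamma_0=\gamma_0(m)\in(0,\frac12]$ such that, under Assumption \ref{asm:norm},
\begin{align}
\Nb_n&\le C2^n,\label{eq:apriori}\\
\Nb_n(1)&\le C\Nb_{n+2}^{1/2}+C\sum_{l\le n+1}\Big(\Vb_l+(\Nb_{l+2}\Vb_l)^{1/2}+2^{-\gamma_0l}\Nb_l\Big).\label{eq:key}
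\end{align}
\end{proposition}

In the opposite direction, $\Nb_n$ controls $\Vb_n$ through a regularization of $\log(1/\rb)$.

\begin{lemma}\label{lem:ell}
Let $k=2^n$. There is a smooth function $\ell$, nonnegative on $\spt T\cap\B_{16}$ and at least $\eps_0k$ where $\rb<2^{-k}$, such that
\[
\int_{\B_r}\big(|\nabla^T\ell|^2+\ell^2\big)\,d\mu\le Ck\,\Eb_n(r)\qquad(r\le16).
\]
Consequently, with $p=m/(m-1)$,
\begin{equation}\label{eq:Sob}
\Vb_n(1)\le C2^n(2^{-n}\Eb_n)^p .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth nonincreasing radial function, constant on $\B_{1/2}$, supported in $\B_1$, and with integral one over $m$-planes through $0$. Put
\[
\ell=\sum_{j<k}\vartheta_j,\qquad\vartheta_j(y)=2^{jm}\int\phi(2^j(y-y'))\,d\mu(y')-1 .
\]
Each $\vartheta_j(y)$ is an average of $\Theta(y,r)-1$ over $r\in[2^{-j-1},2^{-j}]$. This gives the lower bounds and $\ell\le Ck$. With \eqref{eq:Allard} it also gives $\int_{\B_r}\ell\,d\mu\le C\Eb_n(r)$.

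Let $e$ be a unit tangent vector at $y$. By stationarity, in the integral for $\partial_e\vartheta_j(y)$ we may replace $e$ by its normal part at $y'$. The new integrand is at most $C2^{j(m+2)}|(y-y')^\perp|\,|J(y')-J(y)|$, and it is supported in an annulus. The monotonicity formula gives $|\nabla^T\vartheta_j|\le Ca_jD_j^{1/2}$. Hence $|\nabla^T\ell|^2\le C\sum_{j<k}a_j^2$, which proves the integral bound. For \eqref{eq:Sob}, apply the Michael--Simon inequality to $(\ell/k)^2$ times a cutoff, and use $\Eb_n\ge1$ and $p\le2$.
\end{proof}

\section{Reduction to Proposition \ref{prop:key}}

\begin{proposition}\label{prop:bounded}
Under Assumption \ref{asm:norm}, $\sup_n\Eb_n(1)<\infty$.
\end{proposition}

\begin{proof}
Let $1\le r<r'\le3$. Cover $\B_r$ by balls of radius $2^{-h}\simeq r'-r$, with $16\cdot2^{-h}<r'-r$, and apply \eqref{eq:key} and \eqref{eq:Sob} to the rescaled currents. Rescaling shifts the index $j$ by $h$. It therefore shifts $n$ by at most one when $2^n\ge h$, while for smaller $n$ all the quantities are $O(h)$. So both inequalities hold with radius $r$ on the left and $r'$ on the right, with constant $C(r'-r)^{-C}$ and with the indices on the right of \eqref{eq:key} raised by one.

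Since $\mu(\Sing T)=0$, we have $2^{-n}\Vb_n\to0$. Together with \eqref{eq:apriori} and \eqref{eq:key}, this gives $2^{-n}\Eb_n(2)\to0$. Now combine the two inequalities through an intermediate radius, and use $\Eb_n\le C2^n$. With $\bar p=(1+p)/2>1$ we obtain
\begin{equation}\label{eq:rec}
\Eb_n(r)\le\frac C{(r'-r)^C}\Big[\Eb_{n+3}(r')^{1/2}+\sum_{l\le n+6}\Big(2^{-\gamma_0l}\Eb_l(r')+2^l\big(2^{-l}\Eb_l(r')\big)^{\bar p}\Big)\Big].
\end{equation}

\emph{Step 1: a power gain.} This is a De Giorgi iteration. Put $\epsilon=(\bar p-1)/2$, $b=\bar p/\min\{\epsilon,\gamma_0\}$, $r_i=\frac32+2^{-i-1}$ and $\delta_{i+1}=\delta_i^{1+\epsilon}$. We claim that, for suitable $\delta_0$ and $H\ge1$,
\[
\Eb_n(r_i)\le\delta_i2^n\qquad\text{whenever }2^n\ge H\delta_i^{-b}.
\]
Given $\delta_0$, the case $i=0$ holds if $H$ is large. Suppose the claim holds for $i$, and let $2^n\ge H\delta_{i+1}^{-b}$. Then \eqref{eq:rec} gives
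\[
\Eb_n(r_{i+1})\le C^{i+1}\big(2^{(1-\gamma_0)n}+H\delta_i^{-b}+\delta_i^{\bar p}2^n\big)\le3C^{i+1}\delta_i^{\bar p}2^n .
\]
This is at most $\delta_{i+1}2^n$, provided $\delta_0$ is so small that $3C^{i+1}\delta_i^\epsilon\le1$ for every $i$. The claim follows, and it implies $\Eb_n(3/2)\le C_T2^{\theta n}$ for some $\theta<1$.

\emph{Step 2: boundedness.} On any smaller ball, \eqref{eq:rec} improves the exponent $\theta$ to any number larger than $\max\{\theta/2,\ \theta-\gamma_0,\ 1-\bar p(1-\theta)\}$. After finitely many steps we reach, on $\B_{5/4}$, an exponent for which the series in \eqref{eq:rec} converges. Thus
\[
\Eb_n(r)\le C_T(r'-r)^{-C}\,\Eb_{n+3}(r')^{1/2}\qquad(1\le r<r'\le5/4).
\]
Iterate this along the radii $\frac54-2^{-i-2}$. Since $\Eb_{n+3i}^{2^{-i}}\to1$ as $i\to\infty$, we get $\Eb_n(1)\le C_T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:curv}]
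Theorem \ref{thm:curv} follows from Proposition \ref{prop:bounded} and Fatou's lemma.

For Theorem \ref{thm:main}, suppose $\Hc^{m-2}(\Sing T\cap\overline\B_{1/4})>M$. By the existence of subsets of finite measure and the upper density theorem \cite[Theorems 8.13 and 6.2]{Mat}, this set carries a measure $\mathfrak m$ of total mass $|\mathfrak m|\in(M,\infty)$ such that $\mathfrak m(\B_r(x))\le Cr^{m-2}$ for all $x$ and all $r$ below some positive threshold.

Let $k=2^n$ and $\rho=c2^{-k}$. Let $u$ be $\ell$ times a cutoff supported in $\B_{1/2}$ and equal to one on $\B_{1/3}$. If $x\in\spt\mathfrak m$, then $\rb<2^{-k}$ on $\B_\rho(x)$, so $u\ge\eps_0k$ there. The monotonicity formula with weight $u$ gives
\[
\frac d{dr}\Big(r^{-m}\int_{\B_r(x)}u\,d\mu\Big)\ge-r^{-m}\int_{\B_r(x)}|\nabla^Tu|\,d\mu .
\]
Integrating from $\rho$ to $\infty$, we find $k\le C\int|\nabla^Tu(y)|\,(\rho+|x-y|)^{1-m}\,d\mu(y)$. Now integrate in $\mathfrak m$, and use the Cauchy--Schwarz inequality and Lemma \ref{lem:ell}:
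\[
k^2|\mathfrak m|^2\le Ck\,\Eb_n(1)\iint G(\rho+|x-x'|)\,d\mathfrak m(x)\,d\mathfrak m(x').
\]
Here $G(t)=t^{2-m}$ if $m\ge3$, and $G(t)=\log(2/t)$ if $m=2$. The double integral is at most $Ck|\mathfrak m|$ plus a constant independent of $k$. Letting $n\to\infty$ gives $M\le C\sup_n\Eb_n(1)$.
\end{proof}

\section{Overview of the remaining argument}

For a holomorphic hypersurface $\{P=0\}$, the size of the singular set is controlled by Jensen's formula for the discriminant of $P$. Inequality \eqref{eq:key} is a variational substitute for that formula. It is proved as follows.

\begin{enumerate}[Step 1.]
\item In Section \ref{s:P} we write $T$ as the zero set of a canonical function $P$ with values in $\C$.
\item In Section \ref{s:heat} we convolve $P$ with a Gaussian random kernel of width $\sigma$. The zero set of the result is an integral competitor. Its expected mass is smaller than that of $T$ by $\sigma^2$ times a curvature term, up to the cost of a cutoff. This proves \eqref{eq:apriori}.
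\item The cutoff costs $\sigma^2\log(1/\sigma)$, because the smoothing also moves isolated sheets. It moves them by $-(\re\beta+J\im\beta)^\perp$, where $\beta$ is a heavy-tailed random vector. In Section \ref{s:Psi} we approximate $J$ by smooth ambient fields.
\item In Section \ref{s:undo} we use those fields to undo the displacement. The mass gained cancels the logarithm exactly, and \eqref{eq:key} follows in Section \ref{s:end}.
\end{enumerate}

\section{The Defining Function}\label{s:P}

We will often pass from $T$ to its neighbourhoods in the following way. Let $r\le6$, and suppose that $0\le\Phi(x)\le\phi(y)$ whenever $d(x)\le r$ and $y\in\Reg T\cap\B_{2r}(x)$. Averaging in $y$ gives
\begin{equation}\label{eq:transfer}
\int_{\B_4\cap\{d\le r\}}\Phi\,dx\le Cr^2\int_{\B_{16}}\phi\,d\mu .
\end{equation}
In the same way, $|\B_R(x)\cap\{d\le r\}|\le Cr^2R^m$ for $r\le R$. Fix a cutoff $\chi_0\in C_c^\infty(\B_{48})$ equal to one on $\B_{40}$.

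\begin{lemma}\label{lem:P}
There is a compactly supported Lipschitz function $P:\R^{m+2}\to\C$ whose zero set in $\B_{30}$ is $\spt T$, and such that $Z=\nabla P/P$ has the following properties in $\B_{30}$.
\begin{enumerate}[(i)]
\item Off $\spt T$, $Z$ is locally the gradient of a harmonic function. In the sense of distributions, $\re Z$ is a gradient, $\dv\re Z=2\pi\mu$, and $d(\im Z)(X,V)=2\pi(JX\cdot V)\mu$. The last identity says that $T(\alpha)=\frac1{2\pi}\int\im Z\cdot V_\alpha$.
\item Up to a harmonic field bounded by $C$,
\[
Z(x)=\frac1{\omega_m}\int\frac{\bar\nu(y)\cdot(x-y)}{|x-y|^{m+2}}\,\nu(y)\,\chi_0\,d\mu(y).
\]
In particular $|\nabla^lZ|\le C_ld^{-1-l}$.
\item Let $x\in\B_4$, $0<s\le1$ and $\hat d=d(x)+s$. There is $\pf=\pf(x,s)\ge c\hat d^{\,C}$ such that, with $R=\hat d+|x-x'|$,
\[
c\,(d(x')/R)^C\le|P(x')|/\pf\le C(R/\hat d)^C\,d(x')/R .
\]
\item If $v$ is normal to $T$ at $y$ and $|v|<c\rb(y)$, then $|Z(y+v)-\nu/(\nu\cdot v)|\le C(|v|\rb(y))^{-1/2}$.
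\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=-(m\omega_m)^{-1}\int|x-y|^{-m}\chi_0\,d\mu$, so that $\Delta U=2\pi\chi_0\mu$. Slice $T$ by a sphere of radius between $50$ and $51$, and close it up inside that sphere. This gives an integral cycle $T^*$ of mass at most $C$. Its Biot--Savart field $\omega_m^{-1}\int|x-y|^{-m-2}J(y)(x-y)\,d\|T^*\|$ is divergence free, and its differential is as in (i). Its periods are $2\pi$ times linking numbers, so off $\spt T^*$ it is the gradient of an angle $\theta$. Let $P$ be $\exp(U+i\theta)$, multiplied by the cube of a cutoff that equals one on $\B_{30}$ and is supported in $\B_{32}$. This gives (i).

By stationarity, replacing $x-y$ by its normal part in the integral for $\nabla U$ changes it only by a term involving $\nabla\chi_0$. Since $v^\perp+iJv=(\bar\nu\cdot v)\nu$, we get (ii). Comparing this integral with the one for the tangent plane gives (iv).

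For (iii), we have $\log|P(x')|=-\int_0^1\Theta(x',r)\,dr/r+O(1)$, and we set $\log\pf=-\int_{\hat d}^1\Theta(x,r)\,dr/r$. Over $r\ge R$ the two integrals differ by $O(1)$. For $r\le R$ we use $(1-d(x')/r)_+^m\le\Theta(x',r)\le C1_{\{r>d(x')\}}$. In particular $|P|\le Cd$, so $P$ is Lipschitz.
\end{proof}

If $P$ were holomorphic in the normal variable and constant along the tangent plane at $y$, then $Z$ would take values in $\C\nu(y)$. Let $E_y$ be the component of $Z$ Hermitian-orthogonal to $\nu(y)$, and put
\[
\Ic_R(y)=1+\sum_{2^{-j}\ge R}a_j(y)\big(D_j(y)^{1/2}+2^jR\big).
\]
Note that $\Ic_{\lambda R}\le\lambda\Ic_R$ for $\lambda\ge1$.

\begin{lemma}\label{lem:hol}
For $y\in\Reg T\cap\B_{16}$ and $R\le8$,
\[
R^{-m-2}\int_{\B_R(y)}\frac dR\,|E_y|^2\le C\Ic_R(y)^2,\qquad R^{-m-2}\int_{\B_R(y)}|E_y|\le C\Ic_R(y).
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is small. In Lemma \ref{lem:P}(ii), the component of $\nu(y')$ orthogonal to $\nu(y)$ is at most $C|J(y')-J(y)|$, and $|\bar\nu(y')\cdot(x-y')|\le|(y-y')^\perp|+R$. So an annulus $2^{-j-1}\le|y'-y|<2^{-j}$ with $2^{-j}\ge8R$ contributes at most $Ca_j(D_j^{1/2}+2^jR)$ to $E_y(x)$. By Cauchy--Schwarz, the square of the remaining contribution is at most
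\[
\frac C{d(x)}\int_{\B_{8R}(y)}|J(y')-J(y)|^2\,|x-y'|^{-m-1}\,d\mu(y').
\]
Integrating in $x$ gives the first estimate. The second follows because $R/d$ has bounded average on $\B_R(y)$.
\end{proof}

Let $x\in\B_4$, $\hat d=d(x)+s$, and let $y\in\Reg T\cap\B_{16}$ satisfy $|x-y|\le4\hat d$. We regard $P$, $Z$ and $E_y$, evaluated at $x+sz$, as functions of $z$. Then:
\begin{equation}\label{eq:gauss}
\parbox{0.84\textwidth}{$\|P\|_{L^2(\gamma)}\simeq\pf$. Each of $P$, $\hat d\,\nabla P$ and $PE_y/\Ic_{\hat d}(y)$ has $L^2(\gamma)$ norm at most $C\pf$ and standard deviation at most $C\pf s/\hat d$.}
\end{equation}
To see this, sum Lemmas \ref{lem:P}(iii) and \ref{lem:hol} over dyadic annuli. When $d(x)\ge2s$, use also interior estimates for harmonic functions on $\B_{d(x)/2}(x)$, and the Gaussian decay outside that ball. Weights that are powers of $|z|$ can be inserted in the upper bounds. Points $x+sz\notin\B_{30}$ contribute $O(\exp(-c/s^2))$ to all the averages below. Such errors are harmless and we omit them.

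Finally we need an averaging operator. For $r\ge0$ let $k_r(z)=(r^2+|z|^2)^{-m-4}$, and set
\[
\A_r\phi(x)=\frac{\int\phi(y)\,k_r(x-y)\chi_0\,d\mu(y)}{\int k_r(x-y)\chi_0\,d\mu(y)},\qquad J_r=\A_rJ .
\]
This is an average at scale $r+d(x)$. For $l\ge1$ and every constant $\phi_0$,
\begin{equation}\label{eq:Ader}
|\nabla^l\A_r\phi|\le C_l(r+d)^{-l}\,\A_r|\phi-\phi_0| .
\end{equation}
For $y\in\Reg T$ put $\tau_r(y)^2=\A_r|J-J(y)|^2(y)$ and $\bar\tau_r(y)^2=\A_r|J-J_r(y)|^2(y)$. Then $\bar\tau_r\le\tau_r$, and $\bar\tau_r$ takes comparable values at points within distance $r$. Summing over annuli gives
\begin{equation}\label{eq:tau}
\int_{\B_{16}}\tau_r^2\,d\mu\le Cr^2\Nb_n\qquad(2^{-2^n}\le r\le1).
\end{equation}

\section{Gaussian Smoothing}\label{s:heat}

\subsection{A monotone energy}
For $x\in\B_4$ and $t=s^2$ define
\[
K=\int|P(x+sz)|^2\,d\gamma(z),\qquad\langle\phi\rangle=K^{-1}\int\phi\,|P(x+sz)|^2\,d\gamma(z).
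\]
Let $Z^t=\langle Z\rangle$ and $\tilde Z=Z(x+sz)-Z^t$. Introduce
\[
h=\langle\tilde Z\otimes\overline{\tilde Z}\rangle,\qquad\es=\tr h,\qquad\Ss=\es\,\mathrm{Id}-2\re h .
\]
The quadratic map $\Qc(v)=(v\cdot v,\ 2\re v\wedge\im v)$ takes values in $\C\oplus\Lambda^2\R^{m+2}$ and satisfies $|\Qc(v)|=|v|^2$. Write $\langle\Qc(\tilde Z)\rangle=(q,B)$. By the triangle inequality,
\[
W:=\es^2-|q|^2-|B|^2\ge0 .
\]

\begin{lemma}\label{lem:heat}
We have $\partial_t\es=-W+\dv\mathcal J$, where
\[
\mathcal J=\tfrac12\nabla\es+2\es\re Z^t+\re\big((\overline{Z^t}\cdot\nabla)Z^t-(\es+q)\overline{Z^t}\big).
\]
Moreover $\es\,dx\rightharpoonup2\pi\mu$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
We have $\nabla\log K=2\re Z^t$. The average of a fixed function is a quotient of two solutions of the heat equation, so it is annihilated by $\partial_t-\frac12\Delta-2\re Z^t\cdot\nabla$. Since $\es=\langle|Z|^2\rangle-|Z^t|^2$,
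\[
\partial_t\es=\tfrac12\Delta\es+\dv(2\es\re Z^t)-2\es\re\dv Z^t+|\nabla Z^t|^2 .
\]
The field $|P|^2Z$ is Lipschitz, and $Z$ is curl free and divergence free off $\spt T$. Differentiating under the average therefore gives
\[
\dv Z^t=\es+q,\qquad\partial_lZ^t_k-\partial_kZ^t_l=2i\im h_{kl}.
\]
Consequently
\[
|\nabla Z^t|^2=|\es+q|^2+|B|^2+\dv\re\big((\overline{Z^t}\cdot\nabla)Z^t-\overline{Z^t}\dv Z^t\big).
\]
The identity follows from $|\es+q|^2-2\es\re(\es+q)=|q|^2-\es^2$.

By \eqref{eq:gauss}, $\es\le Ct\hat d^{-4}\le C\int t(\sqrt t+|x-y|)^{-m-4}\chi_0\,d\mu(y)$. So every weak limit is at most $C\mu$, and it does not charge $\Sing T$. At a regular point, Lemma \ref{lem:P} shows that the blow-ups of $P$ converge to a multiple of $w=\nu\cdot x$. For that function $\es=4t(|w|^2+2t)^{-2}$, which has integral $2\pi$ over the normal plane.
\end{proof}

The dissipation $W$ controls the tilt. Put $w_k=4^k\int_0^{4^{-k}}\!\int_{\B_2}W\,dx\,dt$.

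\begin{lemma}\label{lem:tilt}
For $k\ge3$, $\ \big(\int_{\B_1}a_k^2\,d\mu\big)^{1/2}\le C\sum_{i\ge k-1}2^{k-i}w_i^{1/2}$.
\end{lemma}

\begin{proof}
We first show that $\es\ge c/t$ when $d(x)\le\sqrt t$. Let $y$ be a nearest point of $\spt T$ and let $r=\delta\sqrt t$. The divergence theorem gives $\int_{\B_r(y)}|Z|\ge cr^{m+1}$, while the set $\{d<c'r\}$ contributes at most $Cc'r^{m+1}$. Thus $|Z|\ge c/r$ on a definite fraction of $\B_r(y)$, on which $|P|\ge c(\delta)\pf$. As $|Z^t|\le C/\sqrt t$, the claim follows by fixing $\delta$ small.

Let $\Upsilon=(q,B)/\es$. Fix $y\in\Reg T$ and $|z_0|\le1$, and follow the curve $t\mapsto(y+\sqrt t\,z_0,t)$. Along it, the derivative of the average of a fixed function $\phi$ is $\langle\phi\,\mathsf s\rangle$. Here $\mathsf s$ is the centered logarithmic derivative of the heat kernel, and $|\mathsf s|\le C(1+|z|^2)/t$. The motion of $Z^t$ does not affect quadratic moments of $\tilde Z$, because $\langle\tilde Z\rangle=0$. Hence
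\[
\dot\Upsilon=\es^{-1}\big\langle(\Qc(\tilde Z)-|\tilde Z|^2\Upsilon)\,\mathsf s\big\rangle .
\]
Now $\langle|\tilde Z|^{-2}|\Qc(\tilde Z)-|\tilde Z|^2\Upsilon|^2\rangle=W/\es$ and $\langle|\tilde Z|^2\mathsf s^2\rangle\le Ct^{-3}$. Therefore $|\dot\Upsilon|\le CW^{1/2}$.

As $t\downarrow0$, $\Upsilon$ tends along the curve to $\Upsilon_0(y)=(0,n_1\wedge n_2)$. Let $\sigma=2^{1-k}$. Minkowski's inequality and Fubini's theorem give
\begin{align*}
\Big(\int_{\B_{3/2}}\sigma^{-m-2}\!\int_{\B_\sigma(y)}|\Upsilon(x,\sigma^2)-\Upsilon_0(y)|^2\,dx\,d\mu(y)\Big)^{1/2}&\le C\int_0^{\sigma^2}\Big(\frac1t\int_{\B_2}W\Big)^{1/2}dt\\
&\le C\sum_{i\ge k-1}2^{-i}w_i^{1/2}.
\end{align*}
If $|y-y'|<2^{-k}$, we compare $\Upsilon_0(y)$ with $\Upsilon_0(y')$ through the points of $\B_\sigma(y)\cap\B_\sigma(y')$. The lemma follows.
\end{proof}

\subsection{The random competitor}
Fix a nonnegative $\zeta_0\in C_c^\infty(\B_3)$ equal to one on $\B_2$, and put $\Dc=\int|\nabla^T\zeta_0|^2\,d\mu$. Let $\sigma=2^{-k}$ with $k$ large. We modify $\zeta_0$ to make it almost constant in the normal directions. Choose a smooth $\chi_\sigma$ that vanishes on $\{d\le\sigma/2\}$, equals one on $\{d\ge\sigma\}$, and has $|\nabla\chi_\sigma|\le C/\sigma$. Set
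\[
\zeta(x)=\zeta_0(x)+\chi_\sigma(x)\,\nabla\zeta_0(x)\cdot\big(\A_0(\id)(x)-x\big).
\]
This function is smooth, is supported in $\spt\zeta_0$, and equals one on $\B_2$. From \eqref{eq:Ader} and $|\nabla\zeta_0|^2\le C\zeta_0$ we get
\begin{equation}\label{eq:zeta}
|\zeta-\zeta_0|\le Cd,\qquad|\nabla\zeta|^2\le C(|\zeta|+d^2).
\end{equation}
For a plane, $\A_0(\id)$ is the orthogonal projection. Hence, if $v$ is normal at $y$ and $\sigma\le|v|<c\rb(y)$,
\begin{equation}\label{eq:zeta2}
|\nabla\zeta(y+v)-\nabla^T\zeta_0(y)|\le C|v|/\rb(y).
\end{equation}

Let $(H_\iota)_{\iota\ge0}$ be the orthonormal Hermite basis of $L^2(\gamma)$, with $H_0=1$ and $H_\iota=z_\iota$ for $1\le\iota\le m+2$. Let $\xi_\iota$ be independent standard complex Gaussians, so that $\E|\xi_\iota|^2=1$. With $s=\sigma|\zeta|$, define
\[
\tilde P(x)=\sum_\iota\xi_\iota\int P(x+s(x)z)H_\iota(z)\,d\gamma(z),\qquad f=\frac{\tilde P}{\xi_0P}.
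\]
Almost surely $\tilde P\in W^{1,2}$, and $f=1$ outside $\spt\zeta_0$. If an integral cycle $T'$ in $\B_4$ agrees with $T$ near $\partial\B_4$, we write
\[
\Fc(T')=\|T'\|(\B_4)-\mu(\B_4).
\]
This is nonnegative by minimality.

\begin{proposition}\label{prop:upper}
Almost surely, the formula
\begin{equation}\label{eq:Txi}
(T_\xi-T)(\alpha)=\frac1{2\pi}\int\im(\nabla f/f)\cdot V_\alpha
\end{equation}
defines an integral cycle $T_\xi$ in $\B_4$. Moreover
\[
\E\,\Fc(T_\xi)\le\sigma^2\Big(2\Dc\log\frac1\sigma-\frac{w_k}{2\pi}+C\mathcal R_k\Big),
\]
where
\[
\mathcal R_k=1+\sum_{j\le k}\mu(\B_{16}\cap\{\rb<2^{-j}\})+\sum_{i\ge0}2^{-\frac32|i-k|}\int_{\B_{16}}\Ic_{2^{-i}}\,d\mu .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the Kac--Rice formula.} For the moment replace $s$ by $\sqrt{t(x)}$, where $t(x)=\delta+\sigma^2\zeta^2$ and $0<\delta\le\sigma^2$. The map $x\mapsto P(x+s(x)\,\cdot)$ is then $C^1$ with values in $L^2(\gamma)$. Truncating the Hermite series gives a smooth Gaussian field, for which $0$ is almost surely a regular value. We use the Kac--Rice formula \cite[Chapter 6]{AW}, and bound the Jacobian by half the squared gradient. The expected mass of the zero set in $\B_4$ is then at most $\frac1{2\pi}\int_{\B_4}\es^s+\delta$ for a sufficiently long truncation, where
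\[
\es^s=\Var\big(Z+(z\cdot Z)\nabla s\big).
\]
The variance is taken with respect to $\langle\cdot\rangle$.

A complex Gaussian variable $F$, centered or not, satisfies
\begin{equation}\label{eq:neg}
\E|F|^{-a}\le C_a(\E|F|^2)^{-a/2}\qquad(0<a<2).
\end{equation}
With \eqref{eq:gauss}, this shows that the logarithmic gradients of our fields have $L^{3/2}$ moments at most $C/d$. As $\delta\downarrow0$ they converge in probability at almost every point, and hence in $L^1$ of the product measure. Along a subsequence, the zero sets therefore converge almost surely to the current \eqref{eq:Txi}. By Fatou's lemma and the closure theorem, $T_\xi$ is integral. Using Lemma \ref{lem:heat} and $\mu(\partial\B_4)=0$, we get
\[
2\pi\,\E\,\Fc(T_\xi)\le\limsup_{\delta\downarrow0}\int_{\B_4}\big(\es^s-\es(\cdot,\delta)\big).
\]

\emph{Step 2: an exact formula.} Gaussian integration by parts gives
\[
\es^s=\es+\nabla t\cdot\re\big(\dv h+2h\re Z^t+(\overline{Z^t}\cdot\nabla)Z^t\big)+|\nabla s|^2\Var(z\cdot Z).
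\]
The moments on the right are evaluated at $(x,t(x))$. Integrating Lemma \ref{lem:heat} over $\{\delta<t<t(x)\}$, we obtain
\begin{equation}\label{eq:exact}
\int\big(\es^s-\es(\cdot,\delta)\big)=-\int\!\!\int_\delta^{t(x)}W+\int\nabla t\cdot\Phi+\int|\nabla s|^2\Var(z\cdot Z),
\end{equation}
where $\Phi=-\frac12\dv\Ss-\Ss\re Z^t+\re(q\overline{Z^t})$. As $\delta\downarrow0$, the first term on the right has upper limit at most $-\sigma^2w_k$.

Write $\Ss(v)=|v|^2\mathrm{Id}-2\re(v\otimes\bar v)$. For a constant vector $v_0$, the tensor $\Ss(Z-v_0)$ is divergence free off $\spt T$, and $|P|^2\Ss(Z-v_0)\in W^{1,1}$. Hence
\[
\dv\Ss=2\langle\Ss(\tilde Z)\re\tilde Z\rangle=-2\re\big\langle(\tilde Z\cdot\tilde Z)\overline{\tilde Z}\big\rangle,\qquad\Phi=\re\big\langle(\tilde Z\cdot\tilde Z)\bar Z\big\rangle-\Ss\re Z^t .
\]

\emph{Step 3: the flux.} Both terms of $\Phi$ vanish if $Z$ takes values in $\C\nu(y)$. Writing $\tilde E_y=E_y-\langle E_y\rangle$, we thus have
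\[
|\Phi|\le C\big\langle|\tilde Z|\,|\tilde E_y|\,(|Z|+|Z^t|)\big\rangle+C\es\,|\langle E_y\rangle|\le Cs^2\hat d^{-4}\,\Ic_{\hat d}(y)
\]
for $|x-y|\le4\hat d$. When $d\le2s$, the last inequality follows from $|P|(|Z|+|Z^t|)\le C\pf(1+|z|)^C/s$ and the second estimate of Lemma \ref{lem:hol}. When $d>2s$, it follows as in \eqref{eq:gauss}, since on $\B_{d/2}(x)$ we have $|\tilde Z|\le C(1+|z|)s/d^2$ and $|\tilde E_y|\le C(1+|z|)s\,\Ic_{\hat d}/d$.

Where $\hat d\simeq2^{-i}$, we have $\sigma|\zeta|\le s\le C\min\{\sigma,2^{-i}\}$. So \eqref{eq:zeta} gives $|\zeta||\nabla\zeta|\,s^2\hat d^{-2}\le C2^{-\frac32|i-k|}$. By \eqref{eq:transfer}, $\int|\nabla t||\Phi|\le C\sigma^2\mathcal R_k$.

\emph{Step 4: the cutoff.} We have $|\nabla s|\le\sigma|\nabla\zeta|$ and $\Var(z\cdot Z)\le C\hat d^{-2}$. On $\{d\le\sigma\}$, \eqref{eq:zeta} gives $|\nabla\zeta|^2\hat d^{-2}\le C+C/(\sigma d)$, whose integral is bounded. On $\{d>\sigma\}$ we have $\Var(z\cdot Z)\le|Z(x)|^2+C\sigma d^{-3}$, and the last term also has bounded integral. It remains to estimate $\int_{\{d>\sigma\}}|\nabla\zeta|^2|Z|^2$.

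Consider first the points $x=y+v$ whose nearest point $y$ satisfies $|v|<c\rb(y)$. We use the area formula, Lemma \ref{lem:P}(iv) and \eqref{eq:zeta2}. These points contribute at most
\[
\int_{\B_{16}}\int_{\sigma<|v|<c\rb(y)}\frac{2|\nabla^T\zeta_0(y)|^2+C(|v|/\rb(y))^{1/2}}{|v|^2}\,dv\,d\mu(y)\le4\pi\Dc\log\frac1\sigma+C .
\]
For any other point $x$, we have $\rb\le Cd(x)$ on $\B_{4d(x)}(x)\cap\spt T$. By \eqref{eq:transfer}, these points contribute at most $C+C\sum_{j\le k}\mu(\B_{16}\cap\{\rb<2^{-j}\})$.
\end{proof}

\subsection{Proof of the a priori bound \eqref{eq:apriori}}
For $\delta>0$, let $\mathcal K\ge1$ be the least number such that $\int_{\B_1}a_k^2\,d\mu\le\mathcal K(1+k+\delta4^k)$ for all $k$ and all $T$ satisfying Assumption \ref{asm:norm}. It is finite because $a_k^2\le C4^k$. By covering and rescaling, the same bound holds on $\B_{16}$ with $C\mathcal K$ in place of $\mathcal K$. Since $\sum_jD_j\le C$, Cauchy--Schwarz gives
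\[
\int_{\B_{16}}\Ic_{2^{-i}}\,d\mu\le C\big(\mathcal K(1+i)(1+i+\delta4^i)\big)^{1/2}.
\]
As $\Fc(T_\xi)\ge0$, Proposition \ref{prop:upper} yields $w_k\le C(\mathcal K(1+k)(1+k+\delta4^k))^{1/2}$ for large $k$. Lemma \ref{lem:tilt} then gives $\mathcal K\le C\mathcal K^{1/2}$. So $\mathcal K\le C$, and \eqref{eq:apriori} follows on letting $\delta\downarrow0$.\qed

\section{An Approximate Complex Structure}\label{s:Psi}

Let $e_1,\dots,e_m$ be an orthonormal tangent frame. The second variation of $T$ along an ambient vector field $Y$ is
\[
\delta^2T(Y)=\int\Big(\sum_i|(\partial_iY)^\perp|^2+(\dv_TY)^2-\sum_{i,k}(e_k\cdot\partial_iY)(e_i\cdot\partial_kY)\Big)d\mu .
\]
Let $\Psi$ be a field of antisymmetric matrices. Summing $\delta^2T$ over its columns gives $\int\qf(\nabla^T\Psi)\,d\mu$, where the quadratic form $\qf$ is as follows. For an $m$-tuple $\Xi=(\Xi_i)$ of antisymmetric matrices, denote by $\Xi_i^\perp$ and $\Xi_i^\top$ the normal and tangential diagonal blocks, and put $\Xi_{ik}=(\Xi_ie_k)^\perp$. Then
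\begin{align*}
\qf(\Xi)={}&\sum_i|\Xi_i^\perp|^2+\frac12\sum_{i,k}|\Xi_{ik}-\Xi_{ki}|^2+\Big|\sum_i\Xi_{ii}\Big|^2\\
&+\Big|\sum_i\Xi_i^\top e_i\Big|^2-\sum_{i,k}\Xi_i^\top e_k\cdot\Xi_k^\top e_i .
\end{align*}
Call $\Xi$ \emph{null} if its diagonal blocks vanish and $\Xi_{ik}$ is symmetric and trace free. We will use three facts. Null tensors lie in the kernel of the bilinear form $\qf$. The tangential block is $\qf$-orthogonal to the other blocks. Finally, $\qf$ vanishes on purely tangential tensors of the form $\Xi_i=v_i\Psi^\top$ with $v_i\in\R$.

We measure the distance from $\Psi$ to $J$ by
\[
\kappa(\Psi)=\int\qf\big(\nabla^T(\zeta_0\Psi)-\nabla^T\zeta_0\otimes J\big)\,d\mu .
\]

\begin{proposition}\label{prop:Psi}
There is $\gamma_0>0$ such that for every $n$ there is a smooth antisymmetric field $\Psi_n$ on $\B_4$ with
\[
\|\Psi_n\|_{C^3}\le C8^{2^n},\qquad\kappa(\Psi_n)\le C2^{-(1+\gamma_0)n}\Nb_n .
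\]
\end{proposition}

Averaging the fields $J_r$ over $2^n$ scales would give only $2^{-n}\Nb_n$, which is not enough. To gain more, we use that nearby tangent planes are almost complex for a common complex structure.

\begin{lemma}\label{lem:null}
At $y\in\Reg T\cap\B_4$, the tensor $\nabla^TJ_r$ differs from a null tensor by at most $C\bar\tau_r\tau_r/r+Cr$.
\end{lemma}

\begin{proof}
Choose an oriented plane $S$ with $\A_r|J-J_S|^2(y)\le2\bar\tau_r^2$, and work in a frame adapted to $S$. Write $J=J_S+\mathsf m+O(|J-J_S|^2)$, where $\mathsf m$ consists of the off-diagonal blocks. Let $[\phi]_a$ be defined like $\A_r\phi(y)$, but with $\partial_ak_r$ in place of $k_r$ in the numerator. In the rest of the proof we omit errors of size $Cr$, which come from $\nabla\chi_0$.

The tangential projection is $\mathrm{Id}+J^2$, so stationarity says that $\sum_a[(\mathrm{Id}+J^2)e_a]_a=0$, where $a$ runs over all $m+2$ directions. The tangential components of this identity give $[1]_i=O(\bar\tau_r/r)$. Its normal components give $\sum_k[\mathsf me_k]_k=O(\bar\tau_r^2/r)$. The condition $\partial T=0$ says that the cyclic sum of $[J_{ab}]_c$ vanishes. Taking two tangential indices and one normal index gives $[\mathsf me_k]_i-[\mathsf me_i]_k=O(\bar\tau_r^2/r)$. Since
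\[
\partial_iJ_r=[J-J_S]_i-(J_r-J_S)[1]_i=[\mathsf m]_i+O(\bar\tau_r^2/r),
\]
the statement holds relative to the plane $S$. Rotating $S$ to the tangent plane at $y$ costs at most $C\tau_r|\nabla J_r|\le C\tau_r\bar\tau_r/r$.
\end{proof}

\begin{lemma}\label{lem:complex}
Let $T$ satisfy Assumption \ref{asm:norm}, let $\rho$ be small, and let $\delta=\rho^{4m}$. Suppose that a smooth matrix field $\tilde J$ satisfies
\[
\int_{\B_4}\big(|J-\tilde J|+|\nabla\tilde J|\big)\,d\mu\le\delta .
\]
Then there is a constant antisymmetric matrix $\Psi$, with $|\Psi|\le C$, such that $\int_{\B_\rho}|(\Psi-J)\nu|^2\,d\mu\le C\rho^{m+1/6}$.
\end{lemma}

\begin{proof}
\emph{Step 1: two discs.} Consider two concentric oriented unit $m$-discs with normals $\nu,\nu'$, and let $g=|\nu\cdot\nu'|$. We claim that their sum has a competitor whose mass is smaller by $cg^6$.

Split off a common $\R^{m-2}$, leaving two discs in $\R^4$ with boundaries $\re(ue^{i\theta})$ and $\re(u'e^{i\theta})$. For oriented $2$-planes in $\R^4$ with projections $\Pi,\Pi'$ and unit $2$-vectors $\vec\pi,\vec\pi'$, the number $\tr(\Pi\Pi')-2\langle\vec\pi,\vec\pi'\rangle$ equals $|u\cdot u'|^2$. It is unchanged on passing to orthogonal complements, so $|u\cdot u'|=g$. Take the harmonic map on $[0,l]\times S^1$ with boundary values $\re(ue^{i\theta})$ and $\re(u'e^{i(\phi-\theta)})$. For the best choice of $\phi$, its energy is $2\pi(\cosh l-g/2)/\sinh l$. Optimizing in $l$ gives an annulus of area at most $2\pi-cg^2$.

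Scale this annulus by $a$, take the product with a ball of radius $1/2$ in $\R^{m-2}$, and close up the ends at a cost $Ca^3$. The gain is $ca^2g^2-Ca^3$. The claim follows with $a=cg^2$.

\emph{Step 2: decomposition of $T$.} The map $\Gamma(x)=(\tilde J(x),\tilde J(x)x)$ satisfies $\int_{\B_4}|\nabla^T\Gamma|\,d\mu\le C\delta$, because $J$ kills tangent vectors. Divide its target into cubes $\Cs$ of side $\sqrt\delta$, and let $T_\Cs=T\mres(\B_4\cap\Gamma^{-1}(\Cs))$. By slicing, for a suitable translate of the grid the numbers $b_\Cs=\|\partial T_\Cs\|(\B_4)$ have sum at most $C\sqrt\delta$.

Call $y$ typical if $|J(y)-\tilde J(y)|\le\sqrt\delta$. The other points have total mass at most $\sqrt\delta$. Consider the cubes for which $\Gamma^{-1}(\Cs)$ contains a typical point $y_\Cs\in\B_\rho$. The support of $T_\Cs$ lies within $C\sqrt\delta$ of the affine tangent plane at $y_\Cs$, and $|J-J(y_\Cs)|\le C\sqrt\delta$ at its typical points. In that plane choose a disc $\Delta_\Cs$, centered at $y_\Cs$ and of radius between $1$ and $2$, such that the part $T'_\Cs$ of $T_\Cs$ lying over it has boundary mass at most $C$.

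The projection of $T'_\Cs$ is given by an integer-valued function of total variation at most $b_\Cs$ on $\Delta_\Cs$. By the Poincar\'e inequality, this function is within $Cb_\Cs$ in $L^1$ of an integer $\theta_\Cs$. If $\theta_\Cs\le0$, the typical mass of $T'_\Cs$ is at most $C$ times the sum of $b_\Cs$ and its atypical mass. Hence, outside a set of measure $C\sqrt\delta$, every point of $\B_\rho$ is typical and belongs to a piece with $\theta_\Cs\ge1$.

For such a piece, the mass of $T'_\Cs$ is at least $\theta_\Cs|\Delta_\Cs|-C\sqrt\delta$. A straight-line homotopy shows that $\partial T'_\Cs-\theta_\Cs\partial\Delta_\Cs$ bounds an integral current of mass at most $C\sqrt\delta$. The sum of two distinct pieces is a restriction of $T$, so it is minimizing. The sum of the two discs is therefore within $C\sqrt\delta$ of being minimizing. Making the discs concentric costs $C\rho$, so Step 1 gives $|\nu(y_\Cs)\cdot\nu(y_{\Cs'})|\le C\rho^{1/6}$. Since $\nu\cdot\nu=0$, we conclude that
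\[
\rho^{-2m}\int_{\B_\rho}\int_{\B_\rho}|\nu(y)\cdot\nu(y')|^2\,d\mu\,d\mu\le C\rho^{1/3}.
\]

\emph{Step 3: the matrix.} The left side above equals $\tr(H\bar H)$, where $H=\rho^{-m}\int_{\B_\rho}\nu\otimes\bar\nu\,d\mu$. Let $\Pi$ be the spectral projection of $H$ onto the eigenvalues at least $\rho^{1/6}$. Then
\[
\tr((\mathrm{Id}-\Pi)H)\le C\rho^{1/6},\qquad\tr(\bar\Pi H)\le\rho^{-1/6}\tr(\bar HH)\le C\rho^{1/6}.
\]
Since $J\nu=-i\nu$, the real antisymmetric matrix $\Psi=-i(\Pi-\bar\Pi)$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Psi}]
For bounded $n$ take $\Psi_n=0$. Otherwise put $L=2^{n-1}$, $\Nb=\Nb_n$ and $\eta=L^{-2\gamma_0}$, with $\gamma_0$ small. We consider the scales $\eps=2^{-i}$ with $L\le i\le2L$.

\emph{Step 1: classification of cubes.} At scale $\eps$, divide $\R^{m+2}$ into cubes $\Cs$ of side $R=\eps\eta^{-3}$. Choose cutoffs $\chi_\Cs\in C_c^\infty(\Cs)$ that equal one at distance at least $\eps/\eta$ from $\partial\Cs$, with $|\nabla^l\chi_\Cs|\le C(\eta/\eps)^l$. Translate the grid so that the boundary layers carry at most a fraction $C\eta^2$ of $\int_{\B_4}\tau_\eps^2\,d\mu$.

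Call $\Cs$ \emph{tilted} if it contains a point $y_\Cs\in\Reg T\cap\B_3$ with $\bar\tau_\eps(y_\Cs)>\eta$. By \eqref{eq:tau}, there are at most $C\eta^{-2}\Nb\eps^{2-m}$ tilted cubes. Put
\[
\rho=\eta^{18m+12},\qquad\delta=\rho^{4m},\qquad R'=2\sqrt{m+2}\,R/\rho,\qquad G=2^{2L}\tau_{2^{-2L}} .
\]
Then $\int_{\B_{16}}G^2\,d\mu\le C\Nb$. Call a tilted cube \emph{good} if $\int_{\B_{4R'}(y_\Cs)}G\,d\mu\le c\delta R'^{\,m-1}$, and \emph{bad} otherwise. For a good cube, Lemma \ref{lem:complex} applies after rescaling $\B_{R'}(y_\Cs)$ to unit size, with $\tilde J=J_{2^{-2L}}$. It gives a constant matrix $\Psi_\Cs$ such that
\begin{equation}\label{eq:good}
\int_\Cs|(\Psi_\Cs-J)\nu|^2\,d\mu\le C\eta^{3m+2}R^m .
\end{equation}

By Vitali's covering lemma, the union $\mathcal B_\eps$ of the bad cubes satisfies
\[
\mu(\mathcal B_\eps)\le\frac{CR'}\delta\int_{\B_4\cap\{G>c\delta/R'\}}G\,d\mu .
\]
Summing a geometric series gives $\sum_\eps\eps^{-2}\mu(\mathcal B_\eps)\le C\eta^{-C(m)}\Nb$. If $\gamma_0$ is small, at least half of the scales therefore satisfy $\eps^{-2}\mu(\mathcal B_\eps)\le C\eta^2\Nb$. We keep only those scales.

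\emph{Step 2: one scale.} Let $\chi=\sum\chi_\Cs$ and $\Psi^\eps=(1-\chi)J_\eps+\sum\chi_\Cs\Psi_\Cs$, with sums over the good cubes. The argument of $\qf$ in $\kappa(\Psi^\eps)$ is
\[
\zeta_0(1-\chi)\nabla^TJ_\eps+\nabla^T(\zeta_0(1-\chi))\otimes(J_\eps-J)+\sum\nabla^T(\zeta_0\chi_\Cs)\otimes(\Psi_\Cs-J).
\]
Discard the null tensor of Lemma \ref{lem:null} from the first term, and call the result $\Xi^\eps$. Write $\Xi^\eps=\Xi'+\Xi''$, where $\Xi'$ is the tangential block of the third term. The cutoffs $\chi_\Cs$ have disjoint supports, so $\qf(\Xi')=0$. Also $|\Xi'|\le C\eta/\eps$.

We claim that $\int|\Xi''|^2\,d\mu\le C\eta^2\Nb$. The first term lives on untilted cubes, boundary layers and bad cubes. On each of these the claim follows from Lemma \ref{lem:null}, \eqref{eq:tau} and the choices made in Step 1. The second term is at most $C\eta\tau_\eps/\eps$. For the third term, use \eqref{eq:good}, the antisymmetry of $\Psi_\Cs-J$, and the bound on the number of tilted cubes.

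The tangential block of $J_\eps-J$ is $O(\tau_\eps^2)$, so that of $\Xi''$ is at most $C\tau_\eps^2/\eps+C\eps$. This bounds the cross term $\qf(\Xi',\Xi'')$. The same pointwise estimates give the last two of the following bounds:
\[
\int|\qf(\Xi^\eps)|\,d\mu\le C\eta\Nb,\qquad|\Xi^\eps|\le C/\eps,\qquad\int|\Xi^\eps|\,d\mu\le C\eta^{-3m-1}\eps\Nb .
\]

\emph{Step 3: averaging.} Among the scales we kept, choose at least $cL/\log L$ whose consecutive ratios are at most $\eta^{3m+2}$. Let $\Psi_n$ be the average of the corresponding fields $\Psi^\eps$. For $\eps'<\eps$ we have
\[
\int|\qf(\Xi^\eps,\Xi^{\eps'})|\,d\mu\le C\eta^{-3m-1}(\eps'/\eps)\Nb .
\]
So the cross terms are no larger in total than the diagonal ones. Hence $\kappa(\Psi_n)\le C\eta\Nb\log L/L$, as required. The $C^3$ bound follows from \eqref{eq:Ader}.
\end{proof}

\section{Removing the Displacement}\label{s:undo}

Let $b_0$ be a small constant and let $\sigma\le b\le b_0$. Denote by $\E_b$ the expectation conditioned on $|\xi_0|=\sigma/b$. Under this conditioning,
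\[
\beta=\frac\sigma{\xi_0}(\xi_1,\dots,\xi_{m+2})
\]
is a complex Gaussian vector of covariance $b^2\mathrm{Id}$. We improve the inequality $\Fc(T_\xi)\ge0$ as follows.

\begin{proposition}\label{prop:lower}
For almost every $b\in[\sigma,b_0]$ and every antisymmetric field $\Psi$ with $\|\Psi\|_{C^3(\B_4)}\le b^{-1/100}$,
\[
\E_b\,\Fc(T_\xi)\ge b^2\big(\Dc-\tfrac14\kappa(\Psi)-Cb^{1/10}\big).
\]
\end{proposition}

Put $\rho=b^{2/3}$ and
\[
X=\zeta_0(\re\beta+J_\rho\im\beta).
\]
We first show that $T_\xi$ is weakly close to the image of $T$ under $\id-X$. For $x\in\B_4\setminus\spt T$, let $\Gc(x)$ be the $\mu$-average over $y\in\B_{2d(x)}(x)$ of $1+\sum_{2^{-j}\ge d(x)}a_j(y)$. For all $r\ge0$ and $R\ge d(x)$, it bounds up to a constant the corresponding averages of $\Ic_R(y)$ and of $(r+d)^{-1}\A_r|J-J(y)|(x)$. In particular $|\nabla J_r|\le C\Gc$. Also $1\le\Gc\le C/d$. By \eqref{eq:apriori} and \eqref{eq:transfer},
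\begin{equation}\label{eq:G}
\int_{\B_4\cap\{d<r\}}\frac rd\,\Gc^2\le Cr^2|\log r|^3\qquad(r\le1/2).
\end{equation}

\begin{lemma}\label{lem:linear}
There is a random variable $\mathcal E\geq0$, with $\E_b\mathcal E\le Cb^{7/6}|\log b|^3$, such that
\[
\Big|\frac1{2\pi}\int\im(\nabla f/f)\cdot V-\int JX\cdot V\,d\mu\Big|\le\mathcal E
\]
for all smooth divergence-free fields $V$ on $\B_4$ with $|V|+\rho|\nabla V|\le\Gc$.
\end{lemma}

\begin{proof}
\emph{Step 1: pointwise estimates.} Write $F=\tilde P/\xi_0=\mathcal L[P(x+s\,\cdot)]$. Given $\xi_0$, the variable $\mathcal L[\phi]$ is Gaussian. Its mean is $\int\phi\,d\gamma$, and its standard deviation is $b/\sigma$ times that of $\phi$. Since $b\ge\sigma$ and $s\le C\sigma$, \eqref{eq:gauss} gives
\[
c\pf\le(\E_b|F|^2)^{1/2}\le C\pf(1+b/\hat d).
\]
Next,
\[
\nabla F=\mathcal L[\nabla P(x+s\,\cdot)]+\mathcal L[z\cdot\nabla P(x+s\,\cdot)]\,\nabla s .
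\]
By \eqref{eq:gauss}, the second term has moments at most $C\pf b/\hat d$. The first has moments at most $C\pf\hat d^{-1}(1+b/\hat d)$, and its component orthogonal to $\nu(y)$ has moments at most $C\pf\,\Ic_{\hat d}(y)(1+b/\hat d)$. Recall that $\im v=J(y)\re v$ for $v\in\C\nu(y)$. Using \eqref{eq:neg} and H\"older's inequality, and averaging in $y$, we obtain
\begin{equation}\label{eq:p1}
\E_b\Big|\im\frac{\nabla f}f-J_0\re\frac{\nabla f}f\Big|\le C\Gc\Big(1+\frac bd\Big),\qquad\E_b\Big|\frac{\nabla f}f\Big|^{3/2}\le C\Big(\frac1d+\frac b{d\hat d}\Big)^{3/2}.
\end{equation}
Where $d\ge b$, Taylor's formula for $P$ gives
\begin{equation}\label{eq:p2}
\big(\E_b\big|f-1-|\zeta|\,\beta\cdot Z\big|^2\big)^{1/2}\le Cb^2/d^2 .
\end{equation}
In particular $|f-1|>\frac12$ with probability at most $C\exp(-cd^2/b^2)$. Finally, at every point,
\begin{equation}\label{eq:p3}
\E_b\big|\log|f|\big|\le Cb/d .
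\end{equation}
For $d\ge b$ this follows from \eqref{eq:p2} and \eqref{eq:neg}. For $d<b$ it follows from the bounds on $F$ and Lemma \ref{lem:P}(iii).

\emph{Step 2: reduction to a shell.} Put $r=b^{5/6}$. Let $\chi$ equal one on $\{d\le r\}$ and vanish on $\{d\ge2r\}$, with $|\nabla\chi|\le C/r$. Let $\phi\in C_c^\infty(\C)$ agree with the argument on the disc of radius $\frac12$ about $1$. Almost surely $\log|f|\in W^{1,1}$. Integrating by parts and using $\dv V=0$, we get
\begin{align*}
\int\im\frac{\nabla f}f\cdot V={}&\int\big(\phi(f)\nabla\chi-\log|f|\,J_0\nabla\chi\big)\cdot V+\int\chi\log|f|\,\dv(J_0V)\\
&+\int\chi\Big(\im\frac{\nabla f}f-J_0\re\frac{\nabla f}f\Big)\cdot V+\int(1-\chi)\Big(\im\frac{\nabla f}f-\nabla(\phi\circ f)\Big)\cdot V .
\end{align*}
In each error term we take absolute values and replace $|V|$ and $\rho|\nabla V|$ by $\Gc$. The resulting bounds do not depend on $V$, and their sum will be $\mathcal E$. By \eqref{eq:G}, \eqref{eq:p3} and \eqref{eq:p1}, the second and third integrals have expectations at most $C(br/\rho)|\log b|^3$ and $Cr^2|\log b|^3$. The last integrand vanishes unless $|f-1|>\frac12$, so its expectation is smaller than any power of $b$.

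On the shell $\{r\le d\le2r\}$ we have $|J_0-J_\rho|\le C\rho\Gc$ and $|J_\rho Z+iZ|+|\im Z-J_\rho\re Z|\le C\rho\Gc/r$. With \eqref{eq:zeta} and \eqref{eq:p2}, this gives
\[
\E_b\big|\log|f|+i\phi(f)-X\cdot Z\big|\le C(b^2/r^2+b\rho\Gc/r).
\]
Up to an error of expectation $C(b^2/r+b\rho)|\log b|^3$, the first integral is therefore
\begin{equation}\label{eq:shell}
\int(X\cdot\im Z)(\nabla\chi\cdot V)-(X\cdot\re Z)(J_\rho\nabla\chi\cdot V).
\end{equation}

\emph{Step 3: evaluation.} Test $d(\im Z)$ on the pair $(\chi X,V)$, and test $d(\re Z)=0$ on the pair $(\chi X,J_\rho V)$. The terms in which a derivative falls on $X$, $V$ or $J_\rho$ are at most $C|\beta|\rho^{-1}\int_{\{d<2r\}}\Gc/d\le C|\beta|(r/\rho)|\log b|^3$. Up to such errors,
\begin{align*}
2\pi\int JX\cdot V\,d\mu&=\int(X\cdot\im Z)(\nabla\chi\cdot V)-(\nabla\chi\cdot X)(\im Z\cdot V),\\
\int(\nabla\chi\cdot X)(J_\rho\re Z\cdot V)&=\int(X\cdot\re Z)(J_\rho\nabla\chi\cdot V).
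\end{align*}
Replacing $\im Z$ by $J_\rho\re Z$ in the last term of the first line costs $C|\beta|\rho|\log b|^3$. So \eqref{eq:shell} equals $2\pi\int JX\cdot V\,d\mu$ up to the same errors. Since $br/\rho=b^2/r=b^{7/6}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Since $\Fc\ge0$, we may restrict to the event $|\beta|\le b^{99/100}$. Its complement has probability smaller than any power of $b$. Define
\[
Y=\zeta_0(\re\beta+\Psi\im\beta),\qquad\varphi=\id+Y,\qquad T''=(\id-X)_\sharp T .
\]
Then $\|Y\|_{C^3}\le\lambda:=Cb^{98/100}$. By \eqref{eq:Ader}, \eqref{eq:tau} and \eqref{eq:apriori},
\begin{equation}\label{eq:X}
|X|+\rho|\nabla X|\le C|\beta|,\qquad\int|\nabla X|^2\,d\mu\le C|\beta|^2|\log b| .
\end{equation}

\emph{Step 1: linearizing the Jacobian.} For $m$-vectors $S$, let $g(x,S)=|\Lambda_m(\nabla\varphi(x))S|-|S|$. This function is $1$-homogeneous in $S$, and its derivatives are $O(\lambda)$ where $|S|\simeq1$. Let $S_\rho=\A_\rho\vec T$. Let $\alpha_0=\partial_Sg(x,S_\rho)$, multiplied by a smooth function of $|S_\rho|$ that equals one on $[\frac12,1]$ and vanishes near $0$. Since $|S_\rho|\le1$, for unit $S$ we have
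\[
|g(x,S)-\langle\alpha_0,S\rangle|\le C\lambda|S-S_\rho|^2\le C_1\lambda(1-\langle S_\rho,S\rangle).
\]
With $\alpha=\alpha_0-C_1\lambda S_\rho$, this becomes
\[
g\le\langle\alpha,S\rangle+C_1\lambda\le g+2C_1\lambda(1-\langle S_\rho,S\rangle).
\]
Integrate the first inequality over $T_\xi$ and the second over $T''$. Using $\Fc(\varphi_\sharp T_\xi)\ge0$ and $\Fc(T'')\ge0$, we obtain
\begin{equation}\label{eq:chain}
\begin{split}
(1+C_1\lambda)\Fc(T_\xi)\ge{}&\Fc(T'')-\Fc(\varphi_\sharp T'')-(T_\xi-T'')(\alpha)\\
&-2C_1\lambda\int_{\B_4}(1-\langle S_\rho,\vec T''\rangle)\,d\|T''\| .
\end{split}
\end{equation}

\emph{Step 2: the errors.} The last integral is at most $C\int_{\B_4}(\tau_\rho^2+|\nabla X|^2)\,d\mu\le C\rho^2|\log b|$.

By \eqref{eq:Ader}, $|\nabla\alpha|+\rho|\nabla^2\alpha|$ is at most $C\lambda\Gc$. On $\B_\rho(y)$, for $y\in\Reg T$, it is also at most $C\lambda(1+\tau_\rho(y)/\rho)$. The homotopy formula and \eqref{eq:X} give
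\[
(T''-T)(\alpha)=\int JX\cdot V_\alpha\,d\mu+O\big(\lambda|\beta|^2\rho^{-1}|\log b|\big).
\]
So \eqref{eq:Txi} and Lemma \ref{lem:linear} bound the expectation of $|(T_\xi-T'')(\alpha)|$ by $Cb^{2+1/10}$.

Finally, expand the masses of $T''$ and $\varphi_\sharp T''$ to second order. The first variations vanish, and \eqref{eq:X} controls the cubic terms. Thus
\begin{align*}
\Fc(T'')-\Fc(\varphi_\sharp T'')&=\tfrac12\delta^2T(X)-\tfrac12\delta^2T(X-Y)+O(b^{2+1/10})\\
&=\delta^2T(X,Y)-\tfrac12\delta^2T(Y)+O(b^{2+1/10}).
\end{align*}

\emph{Step 3: the main term.} The vectors $\re\beta$ and $\im\beta$ are independent, each of covariance $\frac12b^2\mathrm{Id}$. The sum of $\delta^2T(\zeta_0e)$ over an orthonormal basis of $\R^{m+2}$ is $2\Dc$. Writing $\Xi=\nabla^T(\zeta_0\Psi)$, we get
\[
\E_b\big[\delta^2T(X,Y)-\tfrac12\delta^2T(Y)\big]=\frac{b^2}2\Big(\Dc+\int\big(\qf(\nabla^T(\zeta_0J_\rho),\Xi)-\tfrac12\qf(\Xi)\big)\,d\mu\Big).
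\]
By Lemma \ref{lem:null} and \eqref{eq:tau}, $\nabla^T(\zeta_0J_\rho)$ equals $\nabla^T\zeta_0\otimes J$ plus a null tensor, up to an error $C\rho|\log b|$ in $L^1(\mu)$. Also $\qf(\nabla^T\zeta_0\otimes J)=2|\nabla^T\zeta_0|^2$. Completing the square shows that the integral is $\Dc-\frac12\kappa(\Psi)+O(b^{1/2})$. The proposition now follows from \eqref{eq:chain}.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{s:end}

It remains to prove \eqref{eq:key}. The variable $b=\sigma/|\xi_0|$ has density $2\sigma^2b^{-3}\exp(-\sigma^2/b^2)$. For $b\in[\sigma,b_0]$, apply Proposition \ref{prop:lower} with the field $\Psi_l$ of Proposition \ref{prop:Psi}, where $l$ is the largest index such that $C8^{2^l}\le b^{-1/100}$. Then $2^l\le k$, and the values of $b$ assigned to a given $l$ have $db/b$-measure at most $C2^l$. For all other $b$ we use $\Fc\ge0$. Integrating in $b$,
\[
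\E\,\Fc(T_\xi)\ge\sigma^2\Big(2\Dc\log\frac1\sigma-C-C\sum_{2^l\le k}2^{-\gamma_0l}\Nb_l\Big).
\]
The logarithmic term is exactly the one in Proposition \ref{prop:upper}. For large $k$ we therefore have
\begin{equation}\label{eq:wk}
w_k\le C\mathcal R_k+C\sum_{2^l\le k}2^{-\gamma_0l}\Nb_l .
\end{equation}

We now estimate $\mathcal R_k$ for $k\le2^{n+1}$. The first sum in its definition is at most $C\sum_{l\le n+1}\Vb_l$. By \eqref{eq:Allard},
\[
\sum_{j\ge2^{l+1}}\int_{\B_{16}}D_j\,d\mu\le C\mu(\B_{16}\cap\{\rb<2^{-2^l}\})+C2^{-2^l}\le C2^{-l}\Vb_l .
\]
Apply Cauchy--Schwarz on each block $2^{l+1}\le j\le2^{l+2}$. For $i\le2^{n+2}$ this gives
\[
\int_{\B_{16}}\Ic_{2^{-i}}\,d\mu\le C\Nb_{n+2}^{1/2}+C\sum_{l\le n}(\Nb_{l+2}\Vb_l)^{1/2}.
\]
By \eqref{eq:apriori}, the terms of $\mathcal R_k$ with $i>2^{n+2}$ have bounded sum. So, for large $k\le2^{n+1}$, the quantity $w_k$ is bounded by the right side of \eqref{eq:key}. For $k>2^{n+1}$, \eqref{eq:wk} and \eqref{eq:apriori} give $w_k\le Ck$.

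Lemma \ref{lem:tilt} now bounds $\int_{\B_1}a_j^2\,d\mu$ by the right side of \eqref{eq:key} for all large $j\le2^n$. For bounded $j$ the estimate is trivial. This proves Proposition \ref{prop:key}, and with it Theorems \ref{thm:main} and \ref{thm:curv}.\qed

\end{document}
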